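\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[The classical limit at positive density]{On the Classical Limit of a Quantum Gas\\ at Positive Density: Uniformity in the Volume}
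\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Newtonian molecular dynamics is obtained as the classical limit of a quantum gas, with error bounds independent of the number of particles and of the volume. The interaction is not rescaled and may be the Lennard-Jones potential. The particles may be bosons, fermions or distinguishable. Two situations are treated. (a) In thermal equilibrium, at any temperature and density, the multi-time correlation functions of local observables are classical up to an error $O(\hbar^{1/9})$, for times growing like a power of $|\log\hbar|$. In the absence of phase coexistence, they approach those of the classical Gibbs measure. (b) Wave packets follow any classical trajectory along which large local energies are rare enough, with a mean square error $\hbar^{1-o(1)}$ per particle. Both results rest on a modulated energy estimate in which the classical particle system serves as the reference flow.
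\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ particles of unit mass move in the torus $\Lambda=(\bR/\ell\bZ)^d$ and interact through an even pair potential $V$. Writing $X=(x_1,\dots,x_N)$ and $p_k=-i\hbar\nabla_{x_k}$, their wave function solves
\begin{equation}\label{Schr}
i\hbar\partial_t\psi=H\psi\,,\qquad H:=\tfrac12\sum_{k=1}^N|p_k|^2+U(X)\,,\qquad U(X):=\sum_{k<l}V(x_k-x_l)\,.
\end{equation}
The corresponding classical system $Y=(y_j,q_j)_{1\le j\le N}$ obeys Newton's equations
\begin{equation}\label{Newt}
\dot y_j=q_j\,,\qquad\dot q_j=-\sum_{l\ne j}\nabla V(y_j-y_l)\,.
\end{equation}
No small factor multiplies the interaction, and we think of $N$ as proportional to the volume $|\Lambda|=\ell^d$.

Molecular dynamics consists in replacing \eqref{Schr} with \eqref{Newt}. For fixed $N$ this is justified as $\hbar\to0$: see \cite{Hepp,Hag,BR} for smooth potentials and \cite{AFFGP} for singular ones. These results give no uniformity in $N$. Bulk matter calls for the opposite order of limits, since $\hbar$ is small but fixed in molecular units while the sample is arbitrarily large. One is thus led to ask whether the classical limit of the dynamics holds uniformly in the volume.

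Estimates that are uniform in both $N$ and $\hbar$ are known in the mean-field scaling, where $V$ is multiplied by $1/N$: see \cite{GMP,GP17,GP22}, and \cite{GLW} for a recent contribution. The classical limit is also compatible with the thermodynamic limit for lattice spin systems \cite{FKL}, where each site has bounded observables and a fixed set of neighbors. A gas has neither a small coupling constant nor bounded forces, and arbitrarily violent collisions take place somewhere in a large sample. For classical particles, this difficulty was overcome in \cite{Lan,MPP,PPT} by using the invariance of the Gibbs measure to bound the local energies along trajectories. A quantum gas offers no trajectories, and its energy does not control the singular forces. We know of no earlier result, even a qualitative one, on the classical limit of the dynamics of such a gas uniformly in the volume.

\smallskip
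This paper answers the question for gases in thermal equilibrium with potentials of Lennard-Jones type, in any dimension and at any temperature and density (Theorems \ref{ThmEq} and \ref{ThmGibbs}). Away from equilibrium, it reduces the question to a property of the classical trajectory alone (Theorem \ref{ThmWave}).

The main tool is a stability estimate comparing an arbitrary solution of \eqref{Schr} with a well separated solution of \eqref{Newt}. We interpolate the classical velocities by a Lipschitz vector field, and we modulate the quantum energy by this field. The singular forces then appear only in the combination $|x||\nabla V(x)|$, which the energy does control. No particle labels are involved, so that the statistics plays no role in this estimate.

Modulated energies go back to \cite{Bre}; see \cite{Zha} for semiclassical limits and \cite{Ser,GP22} for singular many-body problems with a fluid as reference. Test fields adapted to finitely many moving points were used for vortices and solitons in \cite{CJ,BJ}. Discarding the rare energetic classical particles is in the spirit of \cite{Lan,MPP,PPT}, and the use of a coupling between a quantum and a classical state follows \cite{GP17}.

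\smallskip
Section \ref{SecTools} fixes the assumptions and the phase space formalism, and Section \ref{SecRes} contains the statements. Part \ref{PartStab} is devoted to the stability estimate and to Theorem \ref{ThmWave}. Thermal states are treated in Part \ref{PartTherm}, which depends on Part \ref{PartStab}. The proofs are self-contained.

\section{Potentials, coherent states and local observables}\label{SecTools}

\subsection{The interaction}

Fix $s>\max(2,d)$ and $s'\in(d,s]$, and put
$$
w(x):=|x|^{-s}+|x|^{-s'}\,.
$$
Let $v\in C^3(\bR^d\setminus\{0\})$ be real and even, with
\begin{equation}\label{Hyp}
|x|^j|\nabla^jv(x)|\le Cw(x)\quad\hbox{for }0\le j\le3\,,\qquad\liminf_{x\to0}|x|^sv(x)>0\,.
\end{equation}
The Lennard-Jones potential corresponds to $d=3$, $s=12$, $s'=6$. For $\ell\ge1$ we set $V(x):=\sum_{n\in\bZ^d}v(x+\ell n)$. If $|x|$ now denotes the distance to $0$ in $\Lambda$, then
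\begin{equation}\label{HypV}
|x|^j|\nabla^jV(x)|\le Cw(x)\quad\hbox{for }0\le j\le3\,,\qquad V(x)\ge c\,w(x)-C(1+|x|)^{-s'}\,.
\end{equation}
The positive constants $c,C$, and those implied by $\lesssim$, never depend on $N$, $\ell$, $\hbar$, time, or the level $L$ introduced below.

A configuration is \emph{$r$-separated} if its mutual distances are at least $r$. If $r\le1$, the points $x_l$ are $r$-separated, and $|x-x_l|\ge r$ for all $l$, counting points in dyadic shells gives
\begin{equation}\label{Pack}
\sum_lw(x-x_l)\lesssim r^{-s}\,,\qquad\sum_l(1+|x-x_l|)^{-s'}\lesssim r^{-d}\,.
\end{equation}
For a set of labels $S$, we denote by $X_{S^c}$ the configuration without these particles, and we define
$$
W_S(X):=\sum_{\substack{k<l\\ \{k,l\}\cap S\ne\emptyset}}w(x_k-x_l)\,,\qquad R_r(X):=\sum_{\substack{k<l\\ |x_k-x_l|<r}}|x_k-x_l|^{-s}\,.
$$
The next lemma is a version of a classical stability argument (see \cite{Bas}).

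\begin{Lem}\label{LemRem}
There is $r_*\in(0,1]$ such that, if $r\le r_*$ and $X_{S^c}$ is $r$-separated,
$$
U(X)-U(X_{S^c})\ge cW_S(X)-Cr^{-d}|S|\,,\qquad W_S(X)\lesssim R_r(X)+r^{-s}|S|\,.
$$
\end{Lem}

\begin{proof}
Remove the particles of $S$ one at a time. At each stage, let $\delta$ be the smaller of $r$ and the minimal distance in the remaining configuration. If $\delta<r$, a closest pair has a member in $S$, which we remove. Otherwise we remove any member of $S$.

Let $\Sigma$ be the sum of $w$ over the pairs lost at this stage. By \eqref{HypV} and \eqref{Pack}, we have $\Sigma\lesssim\delta^{-s}$, and $U$ decreases by at least $c\Sigma-C\delta^{-d}$. When $\delta<r$, we also have $\Sigma\ge\delta^{-s}$, so that $C\delta^{-d}\le c\Sigma/2$ if $r_*$ is small. In that case $\delta^{-s}$ is a term of $R_r(X)$ which is never used again. Summing over the stages proves both inequalities.
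\end{proof}

Removing all the particles shows that
\begin{equation}\label{Stable}
U(X)\ge c\sum_{k<l}w(x_k-x_l)-CN\,.
\end{equation}
Hence \eqref{Newt} has a global solution whenever the initial positions are distinct. Likewise, $H$ is defined by its closed quadratic form on the space $\cQ$ of those $\psi\in H^1(\Lambda^N)$ for which $\sum_{k<l}w(x_k-x_l)|\psi|^2$ is integrable. We let $\Pi$ be the projection on symmetric functions (bosons), the projection on antisymmetric functions (fermions), or the identity (distinguishable particles).

\subsection{Coherent states and Husimi functions}

Fix a real, even $\theta\in C_c^\infty(\bR^d)$ supported in the open unit ball, with $\|\theta\|_{L^2}=1$, and put $\theta_r:=r^{-d/2}\theta(\cdot/r)$. Throughout, $\sigma:=\sqrt\hbar\le1/4$. For $z=(\xi,\eta)\in\Lambda\times\bR^d$, set
$$
|z\ra(x):=\theta_\sigma(x-\xi)e^{i\eta\cdot(x-\xi)/\hbar}\,,
$$
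and let $|Z\ra:=|z_1\ra\otimes\dots\otimes|z_N\ra$ for $Z=(\xi_k,\eta_k)_{1\le k\le N}$. By Plancherel's theorem, $\int|Z\ra\la Z|\,dZ=(2\pi\hbar)^{dN}I$. The Husimi function of a unit vector $\psi$ and the quantization of a function $O$ are
$$
Q_\psi(Z):=\frac{|\la Z|\psi\ra|^2}{(2\pi\hbar)^{dN}}\,,\qquad\widehat O:=\int O(Z)\,|Z\ra\la Z|\,\frac{dZ}{(2\pi\hbar)^{dN}}\,.
$$
The Husimi function of a density operator is defined by linearity. We need three of its properties.

First, the $\xi$-marginal of $Q_\psi$ is $|\psi|^2\star(\theta_\sigma^2)^{\otimes N}$. Thus a configuration $X$ with law $|\psi|^2$ can be coupled with $\xi=(\xi_1,\dots,\xi_N)$ so that
\begin{equation}\label{Hus1}
|x_k-\xi_k|\le\sigma\quad\hbox{for all }k\,.
\end{equation}
Second, Plancherel's theorem gives, for each bounded vector field $u$,
\begin{equation}\label{Hus2}
\int|\eta_k-u(\xi_k)|^2Q_\psi(Z)\,dZ=\int_\Lambda\|(p_k-u(y))\theta_\sigma(x_k-y)\psi\|^2dy\,.
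\end{equation}
For $u=0$, this equals $\|p_k\psi\|^2+\hbar\|\nabla\theta\|^2$. Third, $\widehat O$ is a compression of the multiplication by $O$, so that for each number $\lambda$
\begin{equation}\label{Hus3}
\|(\widehat O-\lambda)\psi\|^2\le\int|O(Z)-\lambda|^2Q_\psi(Z)\,dZ\,.
\end{equation}

\subsection{Local observables}

Two phase space configurations are compared through the matching distance
$$
\dist(Z,Y)^2:=\min_\pi\frac1N\sum_{k=1}^N\min\big(1,|\xi_k-y_{\pi(k)}|^2+|\eta_k-q_{\pi(k)}|^2\big)\,,
$$
where $\pi$ runs over all permutations. A \emph{local observable} is a function
$$
O(Z)=\varphi\Big(\sum_k\alpha_1(z_k),\dots,\sum_k\alpha_n(z_k)\Big)\,,
$$
where $\varphi$ is Lipschitz with $|\varphi|\le1$, and the $\alpha_j$ are bounded Lipschitz functions on $\bR^d\times\bR^d$ vanishing for $\xi$ outside a bounded set. It is understood that this set fits in $\Lambda$. Writing $Z-x$ for the translation of all positions, we have
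\begin{equation}\label{Loc}
\int_\Lambda|O(Z-x)-O(Y-x)|\,dx\le C_ON\dist(Z,Y)\,.
\end{equation}
Indeed, moving one particle from $z$ to $z'$ contributes at most $C_O\min(1,|z-z'|)$ to this integral. The operator $\widehat O$ commutes with $\Pi$ and has norm at most $1$. We set $\widehat O(t):=e^{itH/\hbar}\widehat Oe^{-itH/\hbar}$.

\section{The results}\label{SecRes}

All statements assume \eqref{Hyp} and hold for the three choices of $\Pi$.

\subsection{The case of thermal equilibrium}

For $\beta>0$, the quantum and classical Gibbs states are
$$
\rho:=\frac{\Pi e^{-\beta H}}{\cZ_q}\,,\qquad G(dY):=\frac{e^{-\beta H_c(Y)}}{\cZ_c}\,dY\,,\qquad H_c(Y):=\tfrac12\sum_j|q_j|^2+U(y)\,,
$$
where $\cZ_q$ and $\cZ_c$ are the normalizing constants. We write $\Ent$ for relative entropy, and $Y(t)$ for the solution of \eqref{Newt}.

\begin{Thm}\label{ThmEq}
Let $\beta,\bar n>0$. There are $\hbar_0,c_0>0$ with the following property. For all $\hbar\le\hbar_0$, $\ell\ge1$ and $N\le\bar n\ell^d$, there is a translation invariant probability measure $P$ on $(\Lambda\times\bR^d)^N$ such that
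$$
\Ent(P|G)\le\hbar^{4/9}N\,,
$$
and such that, for all local observables $O_1,\dots,O_n$,
\begin{equation}\label{MainEq}
\Big|\Tr\big(\rho\,\widehat O_1(t_1)\cdots\widehat O_n(t_n)\big)-\bE_P\prod_{j=1}^nO_j(Y(t_j))\Big|\le C\hbar^{1/9}
\end{equation}
whenever $|t_1|,\dots,|t_n|\le c_0|\log\hbar|^{\frac12-\frac1s}$. The constant $C$ depends only on $d,v,\theta,\beta,\bar n$ and the observables.
\end{Thm}

The times need not be ordered. The measure $P$ is explicit: one samples the Husimi function of $\rho$, and redraws the positions of the few particles that are too close to another one.

Where several phases coexist, a perturbation that is small per particle can change their weights, which is why Theorem \ref{ThmEq} is stated with $P$. Elsewhere $P$ can be replaced with $G$. Say that a sequence $(N,\ell)$ with $\ell\to\infty$ and $N\le\bar n\ell^d$ has \emph{a single phase} if
$$
\bE_PO-\bE_GO\to0
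$$
for every sequence of translation invariant probability measures with $\Ent(P|G)=o(N)$, and every bounded measurable function $O$ of the unlabelled particles located in a fixed bounded set. This is a static property of the classical gas. Its relation to the uniqueness of the equilibrium state is the variational principle \cite{Geo}, and uniqueness at small activity is proved in \cite{Rue}. We use only the definition.

\begin{Thm}\label{ThmGibbs}
Along a sequence with a single phase, let $\hbar\to0$ at any rate. Then, for all local observables $O_j$ and all $t_1,\dots,t_n\in\bR$,
$$
\Tr\big(\rho\,\widehat O_1(t_1)\cdots\widehat O_n(t_n)\big)-\bE_G\prod_{j=1}^nO_j(Y(t_j))\to0\,.
$$
\end{Thm}

\subsection{The case of wave packets}

For a classical configuration $Y$ with distinct positions, define the local energies and their tail at level $L$ by
$$
e_j(Y):=|q_j|^2+\sum_{l\ne j}w(y_j-y_l)\,,\qquad\tau_L(Y):=\frac1N\sum_{j=1}^Ne_j\,\mathbf 1_{e_j>L/2}\,.
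$$
Along a solution of \eqref{Newt}, put
$$
\tau_L^*(t):=\tau_L(Y(0))+\int_0^t\tau_L(Y(t'))\,dt'\,.
$$
With $\sigma_j:=\min(\sigma,\frac14\min_{l\ne j}|y_j-y_l|)$, let $\Psi_Y$ be the unit vector proportional to
$$
\Pi\,\prod_{j=1}^N\theta_{\sigma_j}(x_j-y_j)e^{iq_j\cdot(x_j-y_j)/\hbar}\,.
$$

\begin{Thm}\label{ThmWave}
There are $L_0,C>0$, depending only on $d,v,\theta$, with the following property. Let $Y(t)$ be any solution of \eqref{Newt}, and let $\psi(t):=e^{-itH/\hbar}\Psi_{Y(0)}$. Then, for all $t\ge0$ and $L\ge L_0$,
\begin{equation}\label{MainWave}
\int\dist(Z,Y(t))^2\,Q_{\psi(t)}(Z)\,dZ\le\exp\Big(C(1+t)L^{\frac12+\frac1s}\Big)\big(\hbar+\tau_L^*(t)\big)\,.
\end{equation}
\end{Thm}

\begin{Rmk}
Suppose that $\frac1N\sum_j\exp(e_j^\gamma)\le M$ on $[0,t]$ for some $\gamma>\frac12+\frac1s$. Taking $L=2(2|\log\hbar|)^{1/\gamma}$ bounds \eqref{MainWave} by $\hbar^{1-o(1)}$, uniformly in $N$ and $\ell$. The exponent $1$ is that of the uncertainty principle. If $Y(0)$ is drawn from $G$, the same bound holds on average for every fixed $t$, by Lemma \ref{LemTail}.
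\end{Rmk}

\part{Stability of a classical trajectory}\label{PartStab}

\section{The modulated energy}\label{SecMod}

In this section we also allow $\Lambda=\bR^d$ and $V=v$. To a large energy level $L$ we associate two lengths and a frequency,
$$
a:=L^{-1/s}\,,\qquad b:=\kappa a\,,\qquad\omega:=\sqrt L/a=L^{\frac12+\frac1s}\,,
$$
where $\kappa\in(0,\frac18]$ will be fixed below. A \emph{reference family} is a finite family of $C^1$ curves $(y_i,q_i)_{i\in I}$ such that
\begin{equation}\label{Ref}
\dot y_i=q_i\,,\qquad|y_i-y_j|\ge a\ \ (i\ne j)\,,\qquad|q_i|\le\sqrt L\,,\qquad|\dot q_i|\le C_*L/a\,.
\end{equation}
Here $C_*$ is the constant in the bound $|x||\nabla V|\le C_*w$. The internal forces and the defects in Newton's equations are
$$
F_i:=-\sum_{j\in I\setminus\{i\}}\nabla V(y_i-y_j)\,,\qquad f_i:=\dot q_i-F_i\,.
$$

Let $\chi\in C_c^\infty(\bR^d)$ be supported in $|x|<\frac12$ and equal to $1$ for $|x|\le\frac14$. Let $\mu\in C_c^\infty(\bR^d)$ vanish for $|x|\ge1$, with $1-\mu(x)$ comparable to $\min(1,|x|^2)$. Define
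$$
u(t,x):=\sum_{i\in I}q_i\,\chi\Big(\frac{x-y_i}a\Big)\,,\qquad m(t,x):=1-\sum_{i\in I}\mu\Big(\frac{x-y_i}b\Big)\,.
$$
On the ball $B_i:=B(y_i,b)$, we have $u=q_i$, and $m$ is comparable to $|x-y_i|^2/b^2$. Outside these balls $m=1$. Moreover $|u|\lesssim\sqrt L$ and $|\nabla u|\lesssim\omega$. For a unit vector $\psi\in\cQ$, set
$$
\cD(X):=L\sum_km(x_k)+R_{4b}(X)\,,\qquad\cE:=\sum_k\|(p_k-u(x_k))\psi\|^2+\la\psi,\cD\psi\ra\,.
$$
The same expression defines $\cE$ for a classical configuration $(x_k,p_k)_{1\le k\le N}$.

\begin{Prop}\label{PropStab}
There are $\kappa$ and $L_0$ such that, for $L\ge L_0$, every reference family with $|I|\le N$ and every normalized solution of \eqref{Schr} in $\cQ$ satisfy
$$
\cE(t)\lesssim e^{C\omega t}\Big(\cE(0)+\frac1\omega\int_0^t\sum_{i\in I}|f_i|^2dt'\Big)\,,\qquad t\ge0\,.
$$
The same bound holds with a solution of \eqref{Newt} in place of $\psi$.
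\end{Prop}

\begin{proof}
We introduce the potential
$$
g(t,x):=\sum_{i\in I}F_i\cdot(x-y_i)\,\chi\Big(\frac{x-y_i}a\Big)\,.
$$
By \eqref{Pack}, $|F_i|\lesssim L/a$ and $|\dot F_i|\lesssim\omega L/a$. With $D_t:=\partial_t+u\cdot\nabla$, it follows that
\begin{equation}\label{Bg}
|g|\lesssim L\,,\qquad|\nabla g|+|D_tu|\lesssim\omega\sqrt L\,,\qquad|D_tg|\lesssim\omega L\,.
\end{equation}

\smallskip\noindent
\textit{Step 1: sorting the particles.}

The constants in this step do not depend on $\kappa$. Fix $t$ and $X$. Call $k$ \emph{matched} if $x_k$ lies in some $B_i$ and no other particle is closer to it than $4b$. In that case we call $i$ \emph{occupied} and set $\delta_i:=x_k-y_i$. Each ball contains at most one matched particle.

Let $S$ be the set of unmatched particles. Since $|I|\le N$, at most $|S|$ balls are unoccupied. An unmatched particle either has $m(x_k)=1$ or belongs to a pair counted in $R_{4b}$. Therefore
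\begin{equation}\label{Count}
L|S|\le L\sum_km(x_k)+2(4\kappa)^sR_{4b}(X)\,,\qquad\sum_i\frac{|\delta_i|^2}{a^2}\lesssim\sum_km(x_k)\,.
\end{equation}

Let $\Gamma(x,x')$ be a symmetric function such that $|\nabla^n\Gamma|\lesssim a^{-n}w(y_i-y_j)$ on $B_i\times B_j$ for $n=0,1,2$ and $i\ne j$. Set
$$
\Delta_\Gamma:=\sum_{\substack{k<l\\ k,l\notin S}}\Gamma(x_k,x_l)-\sum_{\substack{i<j\\ i,j\in I}}\Gamma(y_i,y_j)-\sum_{i\text{ occupied}}\delta_i\cdot\!\sum_{j\in I\setminus\{i\}}\!\nabla_1\Gamma(y_i,y_j)\,.
$$
By Taylor's formula, two occupied balls contribute at most $Ca^{-2}w(y_i-y_j)(|\delta_i|^2+|\delta_j|^2)$. Any other pair of balls contributes at most $Cw(y_i-y_j)$. Since $\sum_{j\ne i}w(y_i-y_j)\lesssim L$, we obtain
\begin{equation}\label{Taylor}
|\Delta_\Gamma|\lesssim L|S|+L\sum_km(x_k)\,.
\end{equation}

\smallskip\noindent
\textit{Step 2: coercivity.}

For a constant $A$ to be chosen, let
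$$
\cV(X):=U(X)-U((y_i)_{i\in I})+\sum_kg(x_k)+AL\sum_km(x_k)\,.
$$
Since $g(x_k)=F_i\cdot\delta_i$ for a matched particle,
$$
\cV=U(X)-U(X_{S^c})+\Delta_V+\sum_{k\in S}g(x_k)+AL\sum_km(x_k)\,.
$$
Assume that $4b\le r_*$ and $b^{-d}\le L$. Apply Lemma \ref{LemRem} with $r=4b$, noting that $W_S\ge R_{4b}$, and use \eqref{Bg}--\eqref{Taylor}. This gives
$$
\cV\ge(c-C\kappa^s)R_{4b}(X)+(A-C)L\sum_km(x_k)\,,
$$
where $c$ and $C$ are independent of $\kappa$ and $A$. We fix $A$ large and $\kappa$ small. Since $s>d$, both assumptions on $b$ then hold for $L\ge L_0$. The second inequality in Lemma \ref{LemRem} yields the matching upper bound, so that
\begin{equation}\label{Coerc}
\cD\lesssim\cV\lesssim\cD\,,\qquad W_S(X)+L|S|\lesssim\cD\,.
\end{equation}
Consequently, with $\pi_k:=p_k-u(x_k)$, the quantity $\cE$ is comparable to
$$
\cH:=\tfrac12\sum_k\|\pi_k\psi\|^2+\la\psi,\cV\psi\ra\,.
$$

\smallskip\noindent
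\textit{Step 3: the time derivative.}

Expanding the square shows that $\cH+U((y_i)_{i\in I})$ is the conserved energy plus one-body terms. We differentiate the latter using Lemma \ref{LemBal} in the appendix. With
$$
\Gamma(x,x'):=(u(x)-u(x'))\cdot\nabla V(x-x')\,,\qquad\Theta:=\nabla g-D_tu+AL\nabla m\,,
$$
the result is
\begin{equation}\label{Deriv}
\begin{aligned}
\frac{d\cH}{dt}={}&-\sum_k\Re\la\pi_k\psi,\nabla u(x_k)\pi_k\psi\ra+\sum_k\Re\la\pi_k\psi,\Theta(x_k)\psi\ra\\
&+\Big\la\psi,\Big[\sum_{k<l}\Gamma(x_k,x_l)-\sum_{i<j}\Gamma(y_i,y_j)+\sum_kD_tg(x_k)\Big]\psi\Big\ra\\
&+\sum_k\Big\la\psi,\Big(AL\,D_tm+\frac{\hbar^2}4\Delta\Div u\Big)(x_k)\psi\Big\ra\,.
\end{aligned}
\end{equation}
For a classical solution, the same identity holds with $\hbar=0$. The first term is $O(\omega\cE)$. For the other terms, observe that on $B_i$
$$
\nabla g-D_tu=-f_i\,,\qquad D_tg=\dot F_i\cdot(x-y_i)\,,\qquad\dot F_i=-\sum_{j\ne i}\nabla_1\Gamma(y_i,y_j)\,.
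$$
Since $|\nabla m|^2\lesssim m/b^2$, the bounds \eqref{Bg} and \eqref{Coerc} give
$$
\sum_k|\Theta(x_k)|^2\lesssim\omega^2\cD+\sum_i|f_i|^2\,.
$$
By the Cauchy--Schwarz inequality, the second term is $O(\omega\cE+\omega^{-1}\sum_i|f_i|^2)$.

Next, $|\Gamma(x,x')|\lesssim\omega\,w(x-x')$ everywhere, because $|\nabla u|\lesssim\omega$. Besides, $\Gamma/\omega$ satisfies the assumption of Step 1, because $u$ is constant on each $B_i$. The square bracket in \eqref{Deriv} is therefore bounded in absolute value by
$$
|\Delta_\Gamma|+C\omega W_S(X)+\sum_{k\in S}|D_tg(x_k)|\lesssim\omega\cD\,.
$$
Finally, $D_tm=0$ everywhere, and $\hbar^2|\Delta\Div u|\lesssim\omega a^{-2}m\le\omega Lm$. Altogether
$$
\Big|\frac{d\cH}{dt}\Big|\lesssim\omega\cH+\frac1\omega\sum_i|f_i|^2\,,
$$
and Gronwall's lemma concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{ThmWave}}\label{SecWave}

We may assume that $\sigma\le b$. Otherwise the right hand side of \eqref{MainWave} exceeds $1$ for $C$ large. Steps 1 and 2 below apply to every normalized solution $\psi$ of \eqref{Schr} in $\cQ$, and will be used again in Part \ref{PartTherm}.

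\smallskip\noindent
\textit{Step 1: discarding the energetic particles.}

Let $J$ be the set of labels $j$ such that $e_j>L$ at some time in $[0,t]$, and let $I$ be its complement. A particle with $e_i\le L$ is at distance at least $a$ from all the others. Thus $(y_i,q_i)_{i\in I}$ is a reference family, and $f_i$ is the force exerted by $J$. We have $|f_i|\lesssim L/a$. By \eqref{Pack}, each $j\in J$ contributes $O(L/a)$ to $\sum_i|f_i|$. Hence
\begin{equation}\label{Defect}
\sum_{i\in I}|f_i|^2\lesssim\omega^2L|J|\,.
\end{equation}

To count $J$, consider the labels with $L/2<e_j<L$ at a given time. For each of them,
$$
|\dot e_j|\lesssim\omega L+\frac1a\sum_{l:\,|q_l|^2>L}w(y_j-y_l)|q_l|\,.
$$
For fixed $l$, the sum of $w(y_j-y_l)$ over these $j$ is $O(L)$ by \eqref{Pack}, and $L|q_l|/a\le\omega|q_l|^2$. So the sum of $|\dot e_j|$ over these labels is $O(\omega N\tau_L)$. Each $j\in J$ either starts with $e_j>L/2$ or crosses the whole interval $(L/2,L)$. Therefore
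\begin{equation}\label{Exc}
\sum_{j\in J}\big(L+e_j(0)\big)\lesssim L|J|+N\tau_L(Y(0))\lesssim\omega N\tau_L^*(t)\,.
\end{equation}

\smallskip\noindent
\textit{Step 2: from the modulated energy to the matching distance.}

Given $Z$, match $k$ with $i\in I$ if $\xi_k$ is the only position of $Z$ in $B_i$, and complete the matching arbitrarily. Under the coupling \eqref{Hus1}, two positions $\xi_k,\xi_l$ in the same ball give $|x_k-x_l|<4b$. Hence
$$
N\dist(Z,Y)^2\lesssim\sum_k\big(m(\xi_k)+|\eta_k-u(\xi_k)|^2\big)+R_{4b}(X)\,.
$$
Now $m(\xi_k)\lesssim m(x_k)+\sigma^2/b^2$. By \eqref{Hus2}, the mean of $|\eta_k-u(\xi_k)|^2$ is at most $C(\|\pi_k\psi\|^2+\omega^2\sigma^2+\hbar^2/\sigma^2)$. The mean of $N\dist(Z,Y)^2$ is thus $O(\cE+N\omega^2\hbar)$.

We combine this with Proposition \ref{PropStab}, \eqref{Defect} and \eqref{Exc}, and absorb the powers of $\omega$ in the exponential:
\begin{equation}\label{Key}
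\int\dist(Z,Y(t))^2Q_{\psi(t)}(Z)\,dZ\le e^{C\omega(1+t)}\Big(\frac{\cE(0)}N+\hbar+\tau_L^*(t)\Big)\,.
\end{equation}

\smallskip\noindent
\textit{Step 3: the initial data.}

The packets forming $\Psi_{Y(0)}$ have disjoint supports, so that $\cE(0)$ can be computed on their product without the projection $\Pi$. On the support of this product, $|x_j-x_l|\ge\frac12|y_j-y_l|$.

A label $i\in I$ has $\sigma_i=\sigma$, does not enter $R_{4b}$, and contributes $O(\hbar+L\hbar/b^2)$. A label $j\in J$ contributes $O(L+e_j(0))$, since $\hbar^2/\sigma_j^2\lesssim1+e_j(0)$. By \eqref{Exc},
$$
\cE(0)\lesssim N\omega^2\hbar+\omega N\tau_L^*(t)\,,
$$
and \eqref{Key} gives \eqref{MainWave}. \qed

\part{Thermal states}\label{PartTherm}

From now on $N\le\bar n|\Lambda|$, and constants may also depend on $\beta$ and $\bar n$.

\section{Bounds on the classical Gibbs measure}

Choose $r_1$ so that a ball of radius $r_1$ has volume at most $1/(2\bar n)$. Given at most $N$ points $x_l$, let $\Lambda'$ be the set of points at distance at least $r_1$ from all of them. Then $|\Lambda'|\ge|\Lambda|/2$, and the integral of $\sum_l|V(x-x_l)|$ over $\Lambda'$ is $O(N)$. By Jensen's inequality,
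\begin{equation}\label{Insert}
\int_{\Lambda'}\exp\Big(-\beta\sum_lV(x-x_l)\Big)dx\ge c|\Lambda|\,.
\end{equation}

\begin{Lem}\label{LemTail}
There is $\lambda\in(0,\beta/4]$ such that, for all small $r$,
\begin{equation}\label{Sep}
\int_{\Lambda^N}e^{-\beta U+\lambda R_r}dX\le\exp\big(Ne^{-\lambda r^{-s}}\big)\int_{\{X\ r\text{-separated}\}}e^{-\beta U}dX\,.
\end{equation}
Moreover, for all large $L$, all $t$ and every law $P$ of $Y(0)$,
\begin{equation}\label{Tail}
\bE_P\,\tau_L(Y(t))\lesssim e^{-cL}+\frac{\Ent(P|G)}N\,.
\end{equation}
\end{Lem}

\begin{proof}
Let $S$ be the set of particles having a neighbor closer than $r$. Then $W_S\ge R_r\ge\frac12r^{-s}|S|$. For small $\lambda$ and $r$, Lemma \ref{LemRem} gives
$$
\beta U(X)-\lambda R_r(X)\ge\beta U(X_{S^c})+2\lambda r^{-s}|S|\,.
$$
Denote by $\cZ^{(n)}$ the integral of $e^{-\beta U}$ over $r$-separated configurations of $n$ points. By \eqref{Insert}, $|\Lambda|\cZ^{(n)}\le C\cZ^{(n+1)}$ for $n<N$. The left hand side of \eqref{Sep} is therefore at most
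$$
\sum_{k=0}^N\binom Nk\big(|\Lambda|e^{-2\lambda r^{-s}}\big)^k\cZ^{(N-k)}\le\big(1+Ce^{-2\lambda r^{-s}}\big)^N\cZ^{(N)}\,,
$$
which proves \eqref{Sep}.

Next, let $K$ be a large constant and put
$$
\cR:=R_{Ka}(y)+\sum_j|q_j|^2\mathbf 1_{|q_j|^2>L/4}\,.
$$
Let $S$ now consist of the particles with $|q_j|^2>L/4$ or with a neighbor closer than $Ka$. Then $L|S|\lesssim\cR$, and $W_S\lesssim\cR$ by Lemma \ref{LemRem}. For $j\notin S$, the bound \eqref{Pack} gives $\sum_{l\notin S\cup\{j\}}w(y_j-y_l)\le L/8$ if $K$ is large. If in addition $e_j>L/2$, this forces $e_j\le4\sum_{l\in S}w(y_j-y_l)$. Hence
$$
N\tau_L\lesssim W_S+\sum_{j\in S}|q_j|^2\lesssim\cR\,.
$$
Under $G$, the momenta are independent Gaussian variables, independent of the positions. Together with \eqref{Sep}, this gives $\log\bE_Ge^{\lambda\cR}\lesssim Ne^{-cL}$. The entropy inequality
$$
\lambda\bE_P\cR\le\Ent(P|G)+\log\bE_Ge^{\lambda\cR}
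$$
proves \eqref{Tail} at $t=0$. The flow preserves $G$, hence also the relative entropy, and \eqref{Tail} follows for all $t$.
\end{proof}

\section{Proof of Theorem \ref{ThmEq}}

Take $L=A_1|\log\hbar|$, with $A_1$ so large that the finitely many quantities $e^{-cL}$ below are at most $\hbar$. For small $\hbar$, we have $\sigma\le b$. The letter $\eps$ stands for any quantity bounded by $CL^C\sqrt\hbar$. Let $Q$ be the Husimi function of $\rho$, let $Z$ have law $Q$, and let $X$ be coupled with $Z$ as in \eqref{Hus1}.

\smallskip\noindent
\textit{Step 1: the free energy.}

We use the inequalities of Berezin and Lieb \cite{Ber,Lieb}, keeping track of the statistics. Let $N_*=N!$ for bosons and fermions, let $N_*=1$ otherwise, and put
$$
M:=N_*(2\pi\hbar)^{dN}\,,\qquad\nu(Z):=N_*\|\Pi|Z\ra\|^2\,.
$$
The number $\nu(Z)$ is at most the number of permutations $\pi$ such that $|\xi_k-\xi_{\pi(k)}|<2\sigma$ for all $k$. Therefore
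\begin{equation}\label{Nu}
\log\nu(Z)\le\#\{(k,l):k\ne l,\ |\xi_k-\xi_l|<2\sigma\}\lesssim\sigma^s\sum_{k<l}w(x_k-x_l)\,.
\end{equation}

Let $\phi_Z$ be the normalization of $\Pi|Z\ra$. If $\xi$ is $a$-separated, then $\nu(Z)=1$, and $\la\phi_Z,H\phi_Z\ra\le H_c(Z)+\eps N$ by \eqref{Pack}. Jensen's inequality and \eqref{Sep} give
$$
M\cZ_q=\int\nu(Z)\la\phi_Z,e^{-\beta H}\phi_Z\ra\,dZ\ge e^{-\eps N}\cZ_c\,.
$$
On the other hand, $Q=\nu\la\phi_Z,\rho\phi_Z\ra/M$. By convexity of $x\log x$,
$$
\int Q\log\frac{MQ}\nu\,dZ\le\Tr\rho\log\rho=-\beta\Tr\rho H-\log\cZ_q\,.
$$
Combining the two bounds, we find
\begin{equation}\label{Free}
\int Q\log Q\,dZ+\beta\Tr\rho H+\log\cZ_c\le\eps N+\bE\log\nu(Z)\,.
\end{equation}

Comparison with a Maxwellian shows that
$$
\int Q\log Q\,dZ\ge-N\log|\Lambda|-\tfrac\beta4\bE\sum_k|\eta_k|^2-CN\,,
$$
and \eqref{Insert} shows that $\log\cZ_c\ge N\log|\Lambda|-CN$. Inserting these bounds in \eqref{Free}, and using \eqref{Stable}, \eqref{Hus2} and \eqref{Nu}, we obtain for small $\hbar$
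\begin{equation}\label{Energy}
\Tr\rho\Big(\sum_k|p_k|^2+\sum_{k<l}w(x_k-x_l)\Big)\lesssim N\,.
\end{equation}
In particular, the right hand side of \eqref{Free} is at most $\eps N$.

\smallskip\noindent
\textit{Step 2: construction of $P$.}

The measure $Q$ may have infinite classical energy, so we modify it. Let $S=S(\xi)$ be the set of $k$ such that $\xi_k$ has a neighbor closer than $a$. Define $Y(0)$ by keeping all momenta and all positions outside $S$, and by drawing the positions in $S$ with density proportional to $e^{-\beta U(\xi_{S^c},\,\cdot\,)}$. Let $P$ be the law of $Y(0)$. It is translation invariant.

For a small constant $c_1>0$, consider the weight
$$
\gamma(Z):=\exp\Big(-\tfrac\beta2\sum_k|\eta_k|^2-\beta U(\xi_{S^c})-c_1L|S|\Big)\,.
$$
By \eqref{Insert}, the normalizing integral for the redrawn positions is at least $(c|\Lambda|)^{|S|}e^{-\beta U(\xi_{S^c})}$. Summing over all possible $S$, the image of $\gamma$ under the Markov kernel $Z\mapsto Y(0)$ has density at most
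$$
e^{-\beta H_c}\sum_S\big(Ce^{-c_1L}\big)^{|S|}\le e^{\eps N-\beta H_c}\,.
$$
Relative entropy decreases under Markov kernels. Together with \eqref{Free} and \eqref{Hus2}, this gives
$$
\begin{aligned}
\Ent(P|G)&\le\int Q\log\frac Q\gamma\,dZ+\log\cZ_c+\eps N\\
&\le\beta\,\bE\big(U(\xi_{S^c})-U(X)\big)+c_1L\,\bE|S|+\eps N\,.
\end{aligned}
$$

The configuration $X_{S^c}$ is $\frac a2$-separated, and $|U(\xi_{S^c})-U(X_{S^c})|\le\eps N$ by \eqref{Pack}. Besides, $W_S(X)\ge cL|S|$ and $W_S(X)\ge R_{4b}(X)$. Apply Lemma \ref{LemRem} with $r=a/2$. If $c_1$ is small and $L$ is large, the terms proportional to $|S|$ are absorbed, and we arrive at
\begin{equation}\label{Small}
\Ent(P|G)+L\,\bE|S|+\Tr\rho R_{4b}\le\eps N\,.
\end{equation}
This proves the entropy bound in the theorem.

\smallskip\noindent
\textit{Step 3: decomposition of the Gibbs state.}

Let $\psi_Z$ be the normalization of $\rho^{1/2}|Z\ra$. Then $\psi_Z\in\cQ$, and
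\begin{equation}\label{Decomp}
\rho=\bE\,|\psi_Z\ra\la\psi_Z|\,.
\end{equation}
We show that the density and the current of $\psi_Z$ are close to those of $Z$. For a smooth real function $h$ and a smooth real vector field $\bh$ on $\Lambda$, put
$$
\begin{aligned}
A[h,\bh]&:=\sum_k\Big(h(x_k)+\tfrac12\big(\bh(x_k)\cdot p_k+p_k\cdot\bh(x_k)\big)\Big)\,,\\
A_Z[h,\bh]&:=\sum_k\big(h(\xi_k)+\bh(\xi_k)\cdot\eta_k\big)\,.
\end{aligned}
$$

\begin{Lem}\label{LemCur}
Fix an integer $n_0>\frac d2+3$. Let $(h,\bh)$ be random, with arbitrary dependence on $Z$, and suppose that $\|(h,\bh)\|_{C^1}\le B$ and $\|(h,\bh)\|_{H^{n_0}}\le B\sqrt N$. Then
$$
\bE\,\big|\la\psi_Z,A[h,\bh]\psi_Z\ra-A_Z[h,\bh]\big|\lesssim B\sqrt\hbar\,N\,.
$$
\end{Lem}

The proof of this lemma is postponed to the end of the section.

\smallskip\noindent
\textit{Step 4: the initial modulated energy.}

Fix $t\ge0$; negative times are treated in the same way. Define $I,J,u,m$ from the trajectory $Y$ as in Section \ref{SecWave}, and take $\psi_Z$ as quantum initial data.

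At time $0$, apply Lemma \ref{LemCur} to $h=|u|^2+L(m-1)$ and $\bh=-2u$. These are sums of at most $N$ bumps with disjoint supports, so that one can take $B=CL^C$. Since $\Tr\rho|p_k|^2\le\bE|\eta_k|^2$, we deduce from \eqref{Decomp} and \eqref{Small} that
$$
\bE\,\cE(0)\le\bE\sum_k\big(|\eta_k-u(\xi_k)|^2+Lm(\xi_k)\big)+\eps N\,.
$$
The terms with $k\notin S\cup J$ vanish. The others add up to at most $C(L|S|+L|J|+N\tau_L(Y(0)))$. By \eqref{Tail} and \eqref{Small}, $\bE\tau_L^*(t)\le(1+t)\eps$. With \eqref{Exc}, this gives $\bE\,\cE(0)\le(1+t)\eps N$.

Given $(Z,Y)$, let $Z'$ be drawn from the Husimi function of $e^{-itH/\hbar}\psi_Z$. Then \eqref{Key} yields
\begin{equation}\label{Final}
\bE\dist(Z',Y(t))^2\le e^{C\omega(1+t)}\sqrt\hbar\le\hbar^{4/9}\,.
\end{equation}
The last inequality holds for $t\le c_0|\log\hbar|^{\frac12-\frac1s}$ and $\hbar\le\hbar_0$ if $c_0$ and $\hbar_0$ are small, because $\omega=(A_1|\log\hbar|)^{\frac12+\frac1s}$.

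\smallskip\noindent
\textit{Step 5: end of the proof.}

The joint law of $(Z',Y(t))$ is invariant under simultaneous translations. For a local observable $O$, the bounds \eqref{Hus3}, \eqref{Loc} and \eqref{Final} therefore give
$$
\bE\,\big\|\big(\widehat O(t)-O(Y(t))\big)\psi_Z\big\|^2\le2\,\bE|O(Z')-O(Y(t))|\le2\bar nC_O\hbar^{2/9}\,.
$$
For fixed $Y$, the quantities $O_j(Y(t_j))$ are numbers of modulus at most $1$. Replacing the operators by these numbers one at a time, starting from the right, we get
$$
\Big\|\Big(\widehat O_1(t_1)\cdots\widehat O_n(t_n)-\prod_jO_j(Y(t_j))\Big)\psi_Z\Big\|\le\sum_j\big\|\big(\widehat O_j(t_j)-O_j(Y(t_j))\big)\psi_Z\big\|\,.
$$
Taking expectations and using \eqref{Decomp} proves \eqref{MainEq}. \qed

\begin{proof}[Proof of Lemma \ref{LemCur}]
The quantization of $Z\mapsto A_Z[h,\bh]$ is $A:=A[h_\sigma,\bh_\sigma]$, where the subscript denotes convolution with $\theta_\sigma^2$. We first show that, for deterministic $(h,\bh)$,
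\begin{equation}\label{Var}
\bE\|(A-A_Z)\psi_Z\|^2\lesssim\hbar N\|(h,\bh)\|_{C^3}^2\,.
\end{equation}
By linearity, we may assume that $h=0$ or $\bh=0$, and that the $C^3$ norm is $1$. Write
$$
(A-A_Z)\rho^{1/2}|Z\ra=[A,\rho^{1/2}]|Z\ra+\rho^{1/2}(A-A_Z)|Z\ra\,.
$$

The first term contributes $\|[A,\rho^{1/2}]\|_{HS}^2$, a multiple of the skew information of \cite{WY}. Let $\rho_\tau:=e^{-i\tau A/\hbar}\rho\,e^{i\tau A/\hbar}$. Expanding in the eigenbases of $\rho_\tau$ and $\rho$, and using $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$, we find
$$
\|\rho_\tau^{1/2}-\rho^{1/2}\|_{HS}^2\le\Tr\rho_\tau(\log\rho_\tau-\log\rho)=\beta(\Tr\rho_\tau H-\Tr\rho H)\,.
$$
The right hand side is nonnegative and vanishes at $\tau=0$. By Lemma \ref{LemBal} and \eqref{Energy}, its second derivative there is $O(N)$. Dividing by $\tau^2$ and letting $\tau\to0$ gives $\|[A,\rho^{1/2}]\|_{HS}^2\lesssim\hbar^2N$.

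In the second term, $A-A_Z=\sum_k(\widehat\alpha_k-\alpha(z_k))$, with $\alpha(z)=h(\xi)+\bh(\xi)\cdot\eta$. The cross terms vanish upon integration, because $\int(\widehat\alpha-\alpha(z))|z\ra\la z|\,dz=0$. For the diagonal terms, Plancherel's theorem gives, for a one-particle wave function $\phi$,
$$
\begin{aligned}
\int|\la z|(\widehat\alpha-\alpha(z))\phi\ra|^2\frac{dz}{(2\pi\hbar)^d}
&=\int_\Lambda\big\|\theta_\sigma(\cdot-y)\widehat\alpha\phi-(h(y)+\bh(y)\cdot p)\theta_\sigma(\cdot-y)\phi\big\|^2dy\\
&\lesssim\sigma^2\|p\phi\|^2+\Big(\sigma^2+\frac{\hbar^2}{\sigma^2}\Big)\|\phi\|^2\,.
\end{aligned}
$$
Summing over the particles and using \eqref{Energy} proves \eqref{Var}.

Now let $(h,\bh)$ be random. Expand it in the real trigonometric modes, with wave vectors $\zeta\in(2\pi/\ell)\bZ^d$. By the Cauchy--Schwarz inequality,
$$
|\la\psi_Z,A\psi_Z\ra-A_Z|\le\|(h,\bh)\|_{H^{n_0}}\,\Xi(Z)\,,
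$$
where $\Xi$ does not depend on $(h,\bh)$. Applying \eqref{Var} to each mode shows that
$$
\bE\,\Xi^2\lesssim\frac{\hbar N}{|\Lambda|}\sum_\zeta(1+|\zeta|)^{6-2n_0}\lesssim\hbar N\,.
$$
Finally, replacing $(h_\sigma,\bh_\sigma)$ with $(h,\bh)$ changes $\la\psi_Z,A\psi_Z\ra$ by at most $CB\sigma\sum_k(1+\|p_k\psi_Z\|)$. This has mean $O(B\sigma N)$ by \eqref{Energy} and \eqref{Decomp}.
\end{proof}

\section{Proof of Theorem \ref{ThmGibbs}}

In view of Theorem \ref{ThmEq}, it remains to compare the classical correlation functions under $P$ and under $G$. The next lemma applies to both measures and replaces the dynamical observable with a static local one. The theorem then follows from the definition of a single phase.

\begin{Lem}
Fix $O_1,\dots,O_n$, $t_1,\dots,t_n$ and $\delta>0$. There are $\delta'>0$, a cube $K$ and a bounded measurable function $O^\sharp$ of the unlabelled particles in $K$ such that
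$$
\Big|\bE_P\prod_jO_j(Y(t_j))-\bE_PO^\sharp\Big|\le\delta
$$
for all large $\ell$ and all translation invariant $P$ with $\Ent(P|G)\le\delta'N$.
\end{Lem}

\begin{proof}
Let $T:=\max_j|t_j|$ and $K:=[-D,D]^d$. Let $Y^K(t)$ solve Newton's equations in $\bR^d$ with potential $v$, starting from the particles of $Y(0)$ located in $K$. Set
$$
O^\sharp:=\frac1{|K|}\int_K\prod_jO_j(Y^K(t_j)-x)\,dx\,.
$$
This function does not depend on $N$ or $\ell$. Below, $o(1)$ refers to $D\to\infty$ at fixed $L$, uniformly for $\ell\ge10D$.

Define $I$ and $J$ from the full trajectory $Y$ on $[-T,T]$. By \eqref{Exc} and \eqref{Tail},
$$
\epsilon:=\frac1{|\Lambda|}\bE\sum_{j\in J}(L+e_j(0))\lesssim\omega(1+T)(e^{-cL}+\delta')\,.
$$
Let $I_K$ consist of the particles of $I$ starting in $K$. They travel a distance at most $T\sqrt L$, so their lifts to $\bR^d$ form a reference family.

The defect $f_i$ of this family has two parts, each of size $O(L/a)$. The first is the force exerted by $J$. By \eqref{Defect} and translation invariance, the sum of its squares over $I_K$ has mean $O(\omega^2\epsilon|K|)$. The second is the force exerted by those periodic images of particles of $I$ which start outside $K$. These images are $a$-separated, so this force is $o(1)$ if $i$ starts farther than $\sqrt D$ from $\partial K$. The other members of $I_K$ number at most $o(1)|K|$.

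For the solution $Y^K$, only particles of $J$ contribute to $\cE(0)$, so that $\bE\,\cE(0)\lesssim\epsilon|K|$. The classical case of Proposition \ref{PropStab} gives
$$
\bE\,\cE(t)\le\epsilon'|K|\quad\hbox{for }|t|\le T\,,\qquad\epsilon':=e^{C\omega(1+T)}(\epsilon+o(1))\,.
$$

Match $Y^K(t)$ with the reference family as in Step 1 of the proof of that proposition. The number of particles left over on either side, and the sum of the squared phase space distances of the matched pairs, are both $O(\cE(t))$. Moreover, near a point $x\in K$ farther than $\sqrt D$ from $\partial K$, the configuration $Y(t)$ differs from the reference family only by particles of $J$. Their mean density is at most $\epsilon$. Arguing as for \eqref{Loc}, and using $\bE|I_K|\le\bar n|K|$, we obtain
$$
\frac1{|K|}\bE\int_K|O_j(Y^K(t)-x)-O_j(Y(t)-x)|\,dx\le C_{O_j}\big(\sqrt{\epsilon'}+\epsilon'\big)+o(1)\,.
$$
Since $\omega=o(L)$, the right hand side is made smaller than $\delta/n$ by choosing $L$ large, then $\delta'$ small and $D$ large. The translation invariance of $P$ concludes the proof.
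\end{proof}

\section{Final remarks}

The condition $s>2$ makes the growth rate $\omega=L^{\frac12+\frac1s}$ smaller than the cost $L$ of a large local energy under the Gibbs measure. The conditions $s,s'>d$ enter through \eqref{Pack}. Thus the Coulomb potential is not covered, nor are hard cores.

Far from equilibrium, the smallness of $\tau_L$ in Theorem \ref{ThmWave} is a hypothesis on the classical trajectory. We have verified it only for laws of small specific entropy relative to a Gibbs measure. Our estimates also do not address transport coefficients, which involve correlations integrated over all space and time. Finally, we have not tried to optimize the exponent $1/9$.

\appendix

\section{The balance laws}

The following identities are formally standard. We justify them on $\cQ$, where the force itself need not have a finite expectation. The operator $A[h,\bh]$ is the one defined before Lemma \ref{LemCur}, and $\mathfrak h$ denotes the quadratic form of $H$.

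\begin{Lem}\label{LemBal}
Let $h$ and $\bh$ be smooth and bounded, together with all their derivatives. Every solution of \eqref{Schr} in $\cQ$ satisfies
$$
\begin{aligned}
\frac d{dt}\la\psi,A[h,0]\psi\ra={}&\sum_k\Re\la p_k\psi,\nabla h(x_k)\psi\ra\,,\\
\frac d{dt}\la\psi,A[0,\bh]\psi\ra={}&\sum_k\Re\la p_k\psi,\nabla\bh(x_k)p_k\psi\ra-\frac{\hbar^2}4\sum_k\la\psi,\Delta\Div\bh(x_k)\psi\ra\\
&-\sum_{k<l}\la\psi,(\bh(x_k)-\bh(x_l))\cdot\nabla V(x_k-x_l)\psi\ra\,.
\end{aligned}
$$
If $A$ is either of these two operators and $\psi\in\cQ$, then $\mathfrak h(e^{-i\tau A/\hbar}\psi)$ is a $C^2$ function of $\tau$. Its second derivative at $0$ is bounded by
$$
C\|(h,\bh)\|_{C^3}^2\Big\la\psi,\Big(N+\sum_k|p_k|^2+\sum_{k<l}w(x_k-x_l)\Big)\psi\Big\ra\,.
$$
\end{Lem}

\begin{proof}
Put $T_\tau:=e^{-i\tau A/\hbar}$ and $\mathfrak h_\tau:=\mathfrak h(T_\tau\cdot,T_\tau\cdot)$. If $\bh=0$, the form $\mathfrak h_\tau$ is obtained by replacing $p_k$ with $p_k-\tau\nabla h(x_k)$. If $h=0$, let $\Phi_\tau$ be the flow of $\bh$. A change of variables gives
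$$
\begin{aligned}
\mathfrak h_\tau(\psi)={}&\tfrac12\sum_k\Big\|D\Phi_\tau(x_k)^{-T}\Big(p_k+\tfrac{i\hbar}2\nabla\log\det D\Phi_\tau(x_k)\Big)\psi\Big\|^2\\
&+\sum_{k<l}\la\psi,V(\Phi_\tau(x_k)-\Phi_\tau(x_l))\psi\ra\,.
\end{aligned}
$$
Since $\Phi_\tau$ is bi-Lipschitz, $T_\tau$ is a strongly continuous group on $\cQ$. Each $\tau$-derivative of $\Phi_\tau(x)-\Phi_\tau(x')$ is $O(|x-x'|)$. By \eqref{HypV}, $\mathfrak h_\tau$ is thus a $C^2$ family of bounded forms on $\cQ$, with the stated bound on the second derivative. In both cases, $-\mathfrak h_0'(\psi)$ is the right hand side of the asserted balance law.

For $\psi$ in the domain of $H$, we have
$$
\la T_\tau\psi,H\psi\ra-\la H\psi,T_{-\tau}\psi\ra=(\mathfrak h_\tau-\mathfrak h_0)(\psi,T_{-\tau}\psi)\,.
$$
Dividing by $\tau$ and letting $\tau\to0$ gives $\frac2\hbar\Im\la A\psi,H\psi\ra=-\mathfrak h'_0(\psi)$. The left hand side is the time derivative of $\la\psi,A\psi\ra$. The time-integrated identity extends to all initial data in $\cQ$ by density.
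\end{proof}

\end{document}
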